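\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand\defn[1]{{\bf #1}}
\renewcommand\AA{{\mathbb A}}
\newcommand\PP{{\mathbb P}}
\newcommand\OO{{\mathcal O}}
\newcommand\Sn{{\mathcal S}_n}
\newcommand\wti{\widetilde}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\diag{diag}

\title{Lower-upper varieties are Cohen--Macaulay: equations, $K$-classes, and generic pipe dreams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Knutson's \emph{lower-upper varieties} $E_w$ are normal and Cohen--Macaulay over any field, and give generators for their ideals. We prove that their equivariant $K$-classes are sums over \emph{generic pipe dreams}, as conjectured by Knutson and Zinn-Justin. It follows that the scheme of pairs of commuting $n\times n$ matrices is normal and Cohen--Macaulay in every characteristic; Sempliner and Yang recently proved this in characteristic $0$ or $>n$.

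Two related conjectures turn out to be false. The equations proposed by Knutson do not cut out $E_{1324}$, and the pipe dream degeneration of $E_{214365}$ has embedded components.
\end{abstract}
\maketitle

\section{Generic pipe dreams in $K$-theory}\label{sec:gpd}

Label each edge of an $n\times n$ grid by an element of $\{1,\ldots,n,\infty\}$, where $\infty$ marks an edge with no pipe. Write $\mathsf W,\mathsf S,\mathsf N,\mathsf E$ for the labels around a square. We allow three kinds of tile:
\begin{itemize}
\item \defn{blank}, where all four labels are $\infty$;
\item \defn{elbow}, where $\mathsf W\ne\mathsf S$ and $(\mathsf N,\mathsf E)=(\mathsf W,\mathsf S)$;
\item \defn{straight}, where $\mathsf W\ne\mathsf S$ and $(\mathsf N,\mathsf E)=(\mathsf S,\mathsf W)$.
\end{itemize}
Following \cite{KZJ24}, such a labelling is a \defn{generic pipe dream} (GPD) for $w\in\Sn$ if the West side reads $1,\ldots,n$ downward, the North side reads $w^{-1}(1),\ldots,w^{-1}(n)$, and the other two sides carry only $\infty$.

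Put $p_{ij}=Ax_i/y_j$ and $q=AB$. Give the tile in row $i$ and column $j$ the weight
\[
\begin{array}{c|cc}
 & \mathsf W<\mathsf S & \mathsf W>\mathsf S\\ \hline
\text{straight} & 1-p_{ij} & q(1-p_{ij})\\
\text{elbow} & 1-q & p_{ij}(1-q)
\end{array}
\qquad\qquad \text{blank: }\ p_{ij}-q .
\]
Up to a sign on the straight tiles, these are $p_{ij}$ times the weights of \cite[\S4]{KZJ24}, taken at $t=q$ and $y/x=1/p_{ij}$. Let $Z_w$ be the sum, over the GPDs for $w$, of the product of the tile weights, and define
\[
\Gamma_w:=(1-q)^{-n}\Big(\prod_{i+j>n+1}p_{ij}^{-1}\Big)\,Z_w .
\]
Let $s_a=(a\ a{+}1)$ act on polynomials by exchanging $x_a$ and $x_{a+1}$, and put
\[
D_aF=\frac{x_{a+1}F-x_a\,s_aF}{x_{a+1}-x_a}.
\]
The next proposition comes from a standard Yang--Baxter argument (compare \cite[proposition 6]{GZJ}). We include the proof to fix the normalizations.

\begin{Proposition}\label{prop:rec}
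The $\Gamma_w$ are determined by the following two properties.
\begin{enumerate}
\item For the longest permutation, $\Gamma_{w_0}=\prod_{i+j\le n}(1-p_{ij})\prod_{i+j\ge n+2}(1-q/p_{ij})$.
\item If $u(a)<u(a+1)$ and $v=us_a$, then $\Gamma_u+q\Gamma_v=(1-qx_a/x_{a+1})\,D_a\Gamma_v$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Pipe $1$ must run along the top row to the last column, and the rest of that column is then blank. By induction there is a single GPD. It is straight above the antidiagonal and blank below it, and $\mathsf W<\mathsf S$ in every nonblank tile.

(2) Consider the free module on the rearrangements of the word $e=(1,\ldots,n,\infty,\ldots,\infty)$ of length $2n$. Let $T_r$ act on the letters $(k,l)$ in positions $r,r+1$ by
\[
(k,l)\mapsto (l,k)\ \text{ if }k<l,\qquad
(q-1)(k,l)+q(l,k)\ \text{ if }k>l,\qquad -(k,l)\ \text{ if }k=l.
\]
This is the module for the Hecke algebra of $\mathcal S_{2n}$ induced from the sign character of the subalgebra on the last $n$ positions. Right multiplication gives an operator $T'_a$ commuting with every $T_r$. It sends a word $\sigma$ to the word $\sigma'$ with the \emph{letters} $a,a+1$ exchanged if $a$ precedes $a+1$, and to $(q-1)\sigma+q\sigma'$ otherwise.

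The matrix entries of $R_r(p)=1-q+(1-p)T_r$, from $(\mathsf W,\mathsf S)$ to $(\mathsf N,\mathsf E)$, are the tile weights. The Hecke relations give
\[
R_r(p)R_{r+1}(p\rho)R_r(\rho)=R_{r+1}(\rho)R_r(p\rho)R_{r+1}(p).
\]
Let $U=U_1\cdots U_n$, where $U_i=R_{i+n-1}(p_{in})\cdots R_i(p_{i1})$. Then $Z_w$ is the coefficient of $(w^{-1}(1),\ldots,w^{-1}(n),\infty,\ldots,\infty)$ in $Ue$. With $\rho=x_{a+1}/x_a$, applying the displayed identity once per column gives $UR_a(\rho)=R_{a+n}(\rho)\,(s_aU)$. Apply both sides to $e$, use $T_ae=T'_ae$, and take the coefficient of the word of $v$:
\[
(1-q)Z_v+(1-\rho)\big(Z_u+(q-1)Z_v\big)=(\rho-q)\,s_aZ_v .
\]
The operator $s_a$ divides $\prod_{i+j>n+1}p_{ij}$ by $\rho$. Hence $(1-\rho)(\Gamma_u+q\Gamma_v)=(1-q/\rho)(s_a\Gamma_v-\rho\Gamma_v)$, which is (2).
\end{proof}

\begin{Example}
There are two GPDs for $w=12$, and
\[
\Gamma_{12}=(1-q)(1-q/p_{22})+(q/p_{22})(1-p_{12})(1-p_{21}).
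\]
\end{Example}

\section{Lower-upper varieties}\label{sec:main}

Let $M$ be the space of $n\times n$ matrices over a field, and $S$ the coordinate ring of $M^2=\{(X,Y)\}$. All our statements can be checked after extending scalars, so in proofs we take the field to be algebraically closed. Write
\[
\xi=XY,\qquad \eta=YX,\qquad t_i=\xi_{ii},\qquad \tau_j=\eta_{jj}.
\]
The \defn{lower-upper scheme} $E$ of \cite{Kn05} is defined by asking that $\xi$ be lower triangular and $\eta$ upper triangular. The group $B_-\times B_+$ of pairs of invertible lower and upper triangular matrices acts on it by $(g,h)\cdot(X,Y)=(gXh^{-1},hYg^{-1})$. Identify $w\in\Sn$ with the matrix having $1$s at the places $(i,w(i))$. The components of $E$ are the \defn{lower-upper varieties}
\[
E_w=\overline{(B_-\times B_+)\cdot\{(w,w^{T}D)\colon D\text{ diagonal}\}}.
\]

To write down their equations, introduce two matrices of power series in $z^{-1}$,
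\[
G=(z-\xi)^{-1}X=X(z-\eta)^{-1},\qquad H=Y(z-\xi)^{-1}=(z-\eta)^{-1}Y,
\]
and, for $0\le a,b\le n$, the polynomials
\[
\chi^w_{ab}=\prod_{i\le a,\ w(i)\le b}(z-\tau_{w(i)}),\qquad
\psi^w_{ab}=\prod_{i>a,\ w(i)>b}(z-\tau_{w(i)}).
\]
Subscripts as in $G_{\le a,\le b}$ select rows and columns. Let $I_w\subseteq S$ be the ideal expressing the following conditions, for all $0\le a,b\le n$:
\begin{itemize}
\item[(E1)] $\xi$ is lower triangular and $\eta$ is upper triangular;
\item[(E2)] $t_i=\tau_{w(i)}$ for all $i$;
\item[(E3)$_{ab}$] $\chi^w_{ab}\,m$ is a polynomial in $z$, for every minor $m$ of $G_{\le a,\le b}$;
\item[(E4)$_{ab}$] $\psi^w_{ab}\,m$ is a polynomial in $z$, for every minor $m$ of $H_{>b,>a}$.
\end{itemize}
In the last two, the generators are the coefficients of the negative powers of $z$. Lemma \ref{lem:basic}(2) gives an equivalent finite list.

\begin{Theorem}\label{thm:main}
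Over any field, $I_w$ is the prime ideal of $E_w$, and $E_w$ is normal and Cohen--Macaulay. For $w=1$, the quadrics \emph{(E1)} and \emph{(E2)} already generate $I_w$.
\end{Theorem}

Give $X_{ij}$ the weight $p_{ij}$ and $Y_{ji}$ the weight $q/p_{ij}$. The \defn{$K$-polynomial} of a multigraded $S$-module is its Hilbert series divided by that of $S$. For the coordinate ring of a subscheme, this is its class in the equivariant $K$-theory of $M^2$.

\begin{Theorem}\label{thm:K}
Over any field, the $K$-polynomial of $E_w$ is $\Gamma_w$.
\end{Theorem}

Theorem \ref{thm:K} was conjectured in \cite[\S4]{KZJ24}. Its lowest-order term is the formula for the cohomology class of $E_w$ in \cite[theorem 4]{KZJ24}, which is proved in detail in \cite{KZJ25}.

Cohen--Macaulayness was conjectured in \cite[\S3]{Kn05}. Where $X$ is invertible, $E_w$ is smoothly equivalent to a component of the fibre square of the Grothendieck--Springer map. Those components are Cohen--Macaulay by Bezrukavnikov and Riche \cite{BR}; for their normality see also \cite{BHS}. We do not use these results.

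Applied to minors of size $\deg\chi^w_{ab}+1$, condition (E3) yields the rank conditions defining the matrix Schubert variety of $w$. Similarly (E4) yields rank conditions on $Y$. Knutson conjectured in \cite[\S3]{Kn05} that (E1), (E2) and these rank conditions define $E_w$. This fails, even set-theoretically.

\begin{Example}\label{ex:1324}
For $w=1324$ the rank conditions are $\det X_{\le2,\le2}=\det Y_{>2,>2}=0$. Let $X$ be the permutation matrix $4231$ and $Y=X^T\diag(0,1,1,0)$. Then $\xi=\eta=\diag(0,1,1,0)$, so (E1), (E2) and the rank conditions hold. But $\chi^w_{22}\,G_{22}=z/(z-1)$, so $(X,Y)\notin E_w$. Mowlavi \cite{Mo} found the corresponding phenomenon in the Grothendieck--Springer setting, where it disproves a conjecture of \cite{BHS}.
\end{Example}

\subsection{The commuting scheme}
Let $C_n\subseteq M^2$ be the scheme defined by $XY=YX$. Artin and Hochster conjectured that it is reduced and Cohen--Macaulay. Ginzburg \cite{Gi} showed that its normalization is Cohen--Macaulay in characteristic $0$. Sempliner and Yang \cite{SY} recently proved the conjecture in characteristic $0$ or $>n$, along with its analogue for other reductive groups, using the categorical local Langlands correspondence. (Other announced proofs of reducedness are listed in \cite{Go}.) Knutson observed in \cite{Kn05} that reducedness would follow from the equations of $E_1$. His degeneration now removes the hypothesis on the characteristic.

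\begin{Corollary}
Over any field, $C_n$ is integral, normal and Cohen--Macaulay, and its $K$-polynomial is $\Gamma_1|_{y=x}$.
\end{Corollary}

\begin{proof}
Give $X_{ij}$ the degree $-i$ and $Y_{ij}$ the degree $j$. The top-degree forms of the entries of $XY-YX$ are, up to sign, the quadrics (E1) and (E2) for $w=1$. So the initial ideal of $C_n$ contains $I_1$, which is prime of dimension $n^2+n$. The pairs with $Y$ a polynomial in $X$ show that $\dim C_n\ge n^2+n$, so the initial ideal equals $I_1$. The three properties, and the Hilbert series, pass from an initial ideal to the original ideal.
\end{proof}

Over $\mathbb C$, a formula of this kind for $C_n$ was obtained in \cite[theorem 3]{GZJ}, assuming Cohen--Macaulayness.

\section{Sweeping by a minimal parabolic}\label{sec:proof}

We prove theorem \ref{thm:main} by showing that the set of matrices $X$ over which it fails has too much symmetry to be nonempty. The idea of moving a bad locus by minimal parabolic subgroups comes from Seshadri's proof that Schubert varieties are normal \cite{Se}. Sweeping $E_w$ by such a subgroup, and then cutting by one equation, is how the cohomological recurrence was obtained in \cite{KZJ14}. What is needed here is a family of ideals closed under that operation, and the $I_w$ form such a family.

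\subsection{First properties of the equations}
Let $V_w$ be the scheme defined by $I_w$.

\begin{Lemma}\label{lem:basic}
\begin{enumerate}
\item $V_w$ is preserved by $B_-\times B_+$ and by scaling $X$ or $Y$. The transposition $(X,Y)\mapsto(X^T,Y^T)$ takes $V_w$ to $V_{w^{-1}}$.
\item Assume \emph{(E1)} and \emph{(E2)}. Then \emph{(E3)}$_{ab}$ and \emph{(E4)}$_{ab}$ say, respectively, that the maximal minors of
\[
\begin{pmatrix}z-\xi_{\le a,\le a}& X_{\le a,\le b}\end{pmatrix},\qquad
\begin{pmatrix}z-\xi_{>a,>a}\\ Y_{>b,>a}\end{pmatrix}
\]
are divisible by $\prod_{i\le a,\,w(i)>b}(z-t_i)$ and by $\prod_{i>a,\,w(i)\le b}(z-t_i)$. Both conditions are automatic if $a$ or $b$ lies in $\{0,n\}$, or if $w=1$.
\item $V_w$ is preserved by translating the entry $X_{nn}$.
\item Let $n\ge2$. If $w(1)\ne1$, then $X_{11}\in I_w$. If $w(1)=1$, then
\[
V_w\cap\{X_{11}\ne0\}\cong\mathbb G_m\times\AA^{2n-1}\times V_{w'},\qquad w'(i)=w(i+1)-1 .
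\]
\end{enumerate}
\end{Lemma}

\begin{proof}
We argue with points valued in an arbitrary algebra.

(1) The group acts by $G\mapsto gGh^{-1}$ and $H\mapsto hHg^{-1}$, and the generators are bihomogeneous. Transposition transposes $G$ and $H$, and exchanges $t$ with $\tau$.

(2) By triangularity,
\[
G_{\le a,\le b}=(z-\xi_{\le a,\le a})^{-1}X_{\le a,\le b},\qquad
H_{>b,>a}=Y_{>b,>a}(z-\xi_{>a,>a})^{-1}.
\]
So up to sign, the maximal minors in the statement are the minors of these two matrices multiplied by $\prod_{i\le a}(z-t_i)$ and $\prod_{i>a}(z-t_i)$ respectively. This proves the first claim. Each condition is therefore automatic when its own divisor is the empty product. By transposition, it is also automatic when the other divisor is. One of the two is empty in each of the listed cases.

(3) The equations (E1) do not involve $X_{nn}$. Adding $c$ to $X_{nn}$ adds $cY_{nn}$ to $t_n$ and $\tau_n$, and fixes the other $t_i$ and $\tau_j$. This preserves (E2) if $w(n)=n$. It also does so otherwise, since then (E4)$_{n-1,n-1}$ gives $Y_{nn}=0$. By (2) it remains to consider $0<a,b<n$. The first matrix in (2) is unchanged, and the second changes by a row operation. The two divisors are also unchanged, as they involve only $t_i$ with $i\le a$, and $\tau_j$ with $j\le b$, respectively.

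(4) The first claim is (E3)$_{11}$. If $X_{11}$ is invertible, there is a unique way to clear the rest of the first row and column of $X$ by adding multiples of that row and column to the others. This uses $2n-2$ parameters in $B_-\times B_+$. Once $X=\diag(x,X')$, condition (E1) forces $Y=\diag(y,Y')$. Then $G=\diag(x/(z-t_1),G')$ and $H=\diag(y/(z-t_1),H')$. As $x$ is invertible, for $a,b\ge1$ the conditions at $(a,b)$ for $w$ become those at $(a-1,b-1)$ for $w'$.
\end{proof}

The dimension counts in the next lemma are those of \cite{Kn05}. We repeat them to cover all characteristics.

\begin{Lemma}\label{lem:generic}
\begin{enumerate}
\item The fibres of $t\colon E\to\AA^n$ have dimension at most $n^2$. Hence $E$ is a complete intersection.
\item $E_w$ is an irreducible component of $V_w$, of dimension $n^2+n$.
\item $E_w$ is normal outside a closed subset of codimension at least $2$.
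\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By scaling and semicontinuity, it suffices to treat $t=0$. There $\xi$ and $\eta$ are strictly triangular. This says that $Y$ is trace-orthogonal to all $\beta X-X\gamma$, with $\beta$ lower and $\gamma$ upper triangular. These matrices form a space of the same dimension as the orbit $B_-XB_+$, because the stabilizer of $X$ is open in the kernel of $(\beta,\gamma)\mapsto\beta X-X\gamma$. There are finitely many orbits, so the fibre has dimension $n^2$.

(2) Suppose (E1) and (E2) hold, with the $t_i$ distinct. Solving entry by entry, moving away from the diagonal, we find unique unitriangular $g\in B_-$ and $h\in B_+$ that diagonalize $\xi$ and $\eta$. They depend regularly on $(X,Y)$. We have $\xi X=X\eta$ and $Y\xi=\eta Y$, so after this change of basis only the entries $X_{i,w(i)}$ and $Y_{w(i),i}$ can be nonzero.

Conversely such pairs lie in $V_w$, since the nonzero entries of $G$ and $H$ are then these entries divided by $z-t_i$. So the open subset of $V_w$ with distinct $t_i$ is irreducible of dimension $(n^2-n)+2n$, and its closure is $E_w$.

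(3) By (1) we may discard the points with more than one coincidence among the $t_k$. So fix $i<j$, and allow only $t_i=t_j$. Run the same elimination, with $g_{ji}$ and the corresponding entry of $h$ set to $0$. It reduces $(X,Y)$ to one $2\times2$ block and $n-2$ blocks of size $1$. So this open part of $E_w$ is isomorphic to an open subset of the product of an affine space with $E_{21}$ or $E_{12}$. The variety $E_{21}$ is linear, and $E_{12}$ is defined by the $2\times2$ minors of
$\left(\begin{smallmatrix}X_{11}&X_{12}&X_{21}\\-Y_{22}&Y_{12}&Y_{21}\end{smallmatrix}\right)$. Both are normal.
\end{proof}

Write $P_w\supseteq I_w$ for the prime ideal of $E_w$.

\subsection{Two adjacent permutations}
Fix $1\le a<n$ and a pair $u$, $v=us_a$ with $u(a)<u(a+1)$. Every permutation belongs to one such pair. Let $\bar\xi$ be the $2\times2$ block of $\xi$ in rows and columns $a,a+1$, and put
\[
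c=\tau_{u(a)},\qquad c'=\tau_{u(a+1)},\qquad f=\xi_{a,a+1},\qquad \alpha=t_a-c .
\]
Let $J$ be the ideal generated by
\begin{itemize}
\item the equations (E1) other than $f$, and the equations (E2) for $i\ne a,a+1$;
\item $\tr\bar\xi-c-c'$ and $\det\bar\xi-cc'$;
\item the equations (E3)$_{a'b}$ and (E4)$_{a'b}$ for all $a'\ne a$ and all $b$.
\end{itemize}
These are the same for $u$ and $v$, and $J+(f)\subseteq I_u\cap I_v$. Let $L\cong GL_2$ be the subgroup of $GL_n$ in rows and columns $a,a+1$, acting by $g\cdot(X,Y)=(gX,Yg^{-1})$. It fixes $\eta$ and preserves $J$.

\begin{Lemma}\label{lem:ideals}
$I_u=J+(f,\alpha)$, and $\alpha I_v\subseteq J+(f)$.
\end{Lemma}

\begin{proof}
Work in $S/(J+(f))$. There (E1) holds, and
\[
t_{a+1}-c'=-\alpha,\qquad t_{a+1}-c=-(t_a-c'),\qquad \alpha\,(t_a-c')=0 .
\]
This takes care of (E2). Write $\equiv$ for equality modulo polynomials in $z$.

Let $m$ be a minor of $G_{\le a,\le b}$, and put $\chi=\chi_{a-1,b}$. Row $a$ of the identity $(z-\xi)G=X$ reads $(z-t_a)G_a=X_a+\sum_{i<a}\xi_{ai}G_i$. If $m$ uses row $a$, expanding along that row expresses $(z-t_a)m$ in terms of minors of $G_{\le a-1,\le b}$, including the empty one, with coefficients free of $z$. Whether or not $m$ uses row $a$, we conclude from (E3)$_{a-1,b}$ and (E3)$_{a+1,b}$ that
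\[
(z-t_a)\chi m\equiv0,\qquad \chi_{a+1,b}\,m\equiv0 .
\]
There are three ranges of $b$:
\[
\begin{array}{c|ccc}
 & \chi^u_{ab}/\chi & \chi^v_{ab}/\chi & \chi_{a+1,b}/\chi\\ \hline
b<u(a) & 1&1&1\\
u(a)\le b<u(a+1) & z-c&1&z-c\\
u(a+1)\le b & z-c&z-c'&(z-c)(z-c')
\end{array}
\]
In the first range there is nothing to prove. In the other two, $\chi^u_{ab}m=(z-c)\chi m\equiv\alpha\chi m$, so (E3)$_{ab}$ for $u$ holds modulo $\alpha$. In the second range we also have $(z-c)\chi m\equiv0$, so $\alpha\chi^v_{ab}m=\alpha\chi m\equiv0$. In the third, $\alpha\chi^v_{ab}m\equiv\alpha(t_a-c')\chi m=0$.

Now let $m$ be a minor of $H_{>b,>a}$, and put $\psi=\psi_{a+1,b}$. Using column $a+1$ of $H(z-\xi)=Y$, we get in the same way
\[
(z-t_{a+1})\psi m\equiv0,\qquad \psi_{a-1,b}\,m\equiv0 .
\]
The ratios of $\psi^u_{ab},\psi^v_{ab},\psi_{a-1,b}$ to $\psi$ are given by the same table, with $c,c'$ exchanged and the three ranges reversed. So the same computation applies, with $(t_a,c,c',\alpha)$ replaced by $(t_{a+1},c',c,-\alpha)$.
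\end{proof}

Put $B_L=L\cap B_-$, and identify $B_L\backslash L$ with $\PP^1$ by taking the first row $\lambda=(\lambda_1,\lambda_2)$ of $g\in GL_2$. Let $\pi\colon\PP^1\times M^2\to M^2$ be the projection. Given a $B_L$-equivariant $S$-module $N$, pull it back along the action map $L\times M^2\to M^2$ and descend to a sheaf $\wti N$ on $\PP^1\times M^2$. This functor is exact, takes $S$ to $\OO$, and commutes with $\Ext$. The support of $\wti N$ consists of the points $(B_Lg,(X,Y))$ with $g\cdot(X,Y)$ in the support of $N$.

\begin{Lemma}\label{lem:onto}
For $w\in\{u,v\}$, the map $S/J\to\pi_*(\OO/\wti I_w)$ is onto, and $R^1\pi_*(\OO/\wti I_w)=0$.
\end{Lemma}

\begin{proof}
The ideal $I_w$ is generated by $J$, the first row of $\bar\xi-\tau_{w(a)}$, and (E3)$_{ab}$, (E4)$_{ab}$ for all $b$. In (E3) we need only the minors that use row $a$ of $G$, and in (E4) only those that use column $a+1$ of $H$. The others give elements of $J$.

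Now replace $(X,Y)$ by $g\cdot(X,Y)$. The ideal $J$ and the $\tau_j$ do not change. The first row of $g(\bar\xi-\tau_{w(a)})g^{-1}$ generates the same ideal as $\lambda(\bar\xi-\tau_{w(a)})$. Row $a$ of $gG$ is linear in $\lambda$, and so is column $a+1$ of $(\det g)Hg^{-1}$.

Hence $\wti I_w$ is generated by forms of degree $0$ and $1$ in $\lambda$. So it is a quotient of a sum of copies of $\OO$ and $\OO(-1)$. Since $R^2\pi_*=0$, we get $R^1\pi_*\wti I_w=0$. Both claims follow from $0\to\wti I_w\to\OO\to\OO/\wti I_w\to0$.
\end{proof}

We will use the following form of Nakayama's lemma. Let $\Omega\subseteq M$ be open, and $N$ a finitely generated module graded by degree in $Y$. If $N$ vanishes along $\Omega\times\{0\}$, then it vanishes on $\Omega\times M$. This applies when $N=fN$ on $\Omega\times M$, since $f$ vanishes at $Y=0$.

\begin{Lemma}\label{lem:good}
Let $\Omega\subseteq M$ be open, and suppose that $I_u=P_u$ and $I_v=P_v$ on $\Omega\times M$. Then on $\Omega\times M$ the sequences
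\begin{gather}
0\to S/I_v\xrightarrow{\ \alpha\ }S/(J+(f))\to S/I_u\to0,\label{eq:ses1}\\
0\to S/J\xrightarrow{\ f\ }S/J\to S/(J+(f))\to0\label{eq:ses2}
\end{gather}
are exact. Moreover, on $\Omega\times M$ we have $\pi_*(\OO/\wti I_w)=S/J$ and $\pi_*(\wti P_w/\wti I_w)=0$ for $w\in\{u,v\}$.
\end{Lemma}

\begin{proof}
We work on $\Omega\times M$ throughout. By lemma \ref{lem:ideals}, the sequence \eqref{eq:ses1} is defined and right exact. On $E_v$ the function $\alpha$ equals $c'-c\ne0$, so it is a nonzerodivisor on $S/I_v$. Hence the first map in \eqref{eq:ses1} stays injective after composing with the projection to $S/I_v$. This proves exactness, and also that $J+(f)=P_u\cap P_v$.

The set $L\cdot E_v$ is irreducible. It is stable under $B_-\times B_+$, because $LB_-$ is a group. It contains the points $(u,u^TD)$, so its closure contains $E_u$. By symmetry, $L\cdot E_u$ and $L\cdot E_v$ have the same closure. Let $\mathfrak p$ be its prime ideal. Then $J\subseteq\mathfrak p$, as $J$ is $L$-stable. Also $f\notin\mathfrak p$, as $\bar\xi$ is not scalar at a general point of $E_v$.

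From $\mathfrak p\subseteq P_u\cap P_v=J+(f)$ we now get $\mathfrak p=J+f\mathfrak p$. By Nakayama's lemma $\mathfrak p=J$, which gives \eqref{eq:ses2}.

Finally consider
\[
S/J\to\pi_*(\OO/\wti I_w)\to\pi_*(\OO/\wti P_w).
\]
The ideal $\wti P_w$ defines a variety with image $L\cdot E_w$, so the composite has kernel $\mathfrak p/J=0$. The first map is onto by lemma \ref{lem:onto}. So it is an isomorphism, and the kernel $\pi_*(\wti P_w/\wti I_w)$ of the second map is zero.
\end{proof}

\subsection{Moving the bad locus}

\begin{Lemma}\label{lem:spread}
Let $n\ge2$. For $w\in\Sn$, let $N_w$ be a finitely generated $S$-module, equivariant for $B_-\times B_+$ and graded by degree in $Y$. Let $\Omega$ be the open set of those $X$ for which $(X,0)$ lies in the support of no $N_w$. Suppose that
\begin{enumerate}
\item $\Omega$ contains $\{X_{11}\ne0\}$, and is preserved by transposition and by translating $X_{nn}$;
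\item for each $a$ and $w$, there is an integer $d$ such that $\pi_*(\wti N_w(d))$ vanishes on $\Omega\times M$.
\end{enumerate}
Then every $N_w$ is zero.
\end{Lemma}

\begin{proof}
Fix $a$. Each $N_w$ vanishes on $\Omega\times M$. So over $\Omega\times M$ the support of $\wti N_w$ misses the section $\lambda=(1,0)$, and is therefore affine over the base. By (2), $\wti N_w$ vanishes over $\Omega\times M$. This says that $L\Omega\subseteq\Omega$.

As $a$ varies, the groups $L$ generate $GL_n$. So the complement of $\Omega$ is stable under left multiplication by $GL_n$, and by transposition also under right multiplication. Suppose it is nonempty. Translating $X_{nn}$ shows that it contains a nonzero matrix, and hence one with $X_{11}\ne0$. This contradicts (1).
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
The last sentence of the theorem follows from lemma \ref{lem:basic}(2). For the rest we use induction on $n$. When $n=1$ we have $I_w=0$. When $n\ge2$, lemma \ref{lem:basic}(4) shows that $V_w\cap\{X_{11}\ne0\}$ is empty if $w(1)\ne1$. If $w(1)=1$, it is integral and Cohen--Macaulay and meets the component $E_w$, so it is an open subscheme of $E_w$.

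\emph{Primality.} Take $N_w=P_w/I_w$ in lemma \ref{lem:spread}. The translations of $X_{nn}$ form a connected group preserving $V_w$, so they preserve its component $E_w$. Transposition takes $E_w$ to $E_{w^{-1}}$. Together with the previous paragraph, this gives hypothesis (1). Lemma \ref{lem:good} gives hypothesis (2), with $d=0$. Hence $I_w=P_w$ for all $w$, and the conclusions of lemma \ref{lem:good} hold on all of $M^2$.

\emph{Cohen--Macaulayness.} Fix $m>n^2-n=\operatorname{codim}E_w$, and take $N_w=\Ext^m_S(S/I_w,S)$. Hypothesis (1) holds as before. For (2), fix $a$ and a pair $u,v$. By \eqref{eq:ses1}, the module $\Ext^m_S(S/(J+(f)),S)$ vanishes on $\Omega\times M$. By \eqref{eq:ses2}, multiplication by $f$ is then onto on $\Ext^{m-1}_S(S/J,S)$ there. By Nakayama's lemma, $\Ext^{m-1}_S(S/J,S)$ vanishes on $\Omega\times M$.

For $w\in\{u,v\}$, lemmas \ref{lem:onto} and \ref{lem:good} give $R\pi_*(\OO/\wti I_w)=S/J$. By relative duality,
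\[
R^m\pi_*\,R\mathcal Hom\big(\OO/\wti I_w,\OO(-2)\big)\cong\Ext_S^{m-1}(S/J,S).
\]
Since $R^i\pi_*=0$ on sheaves for $i>1$, the left side surjects onto
\[
\pi_*\,\mathcal Ext^m\big(\OO/\wti I_w,\OO(-2)\big)=\pi_*\big(\wti N_w(-2)\big).
\]
So (2) holds with $d=-2$, and $N_w=0$. As $m>n^2-n$ was arbitrary, $E_w$ is Cohen--Macaulay.

\emph{Normality} now follows from lemma \ref{lem:generic}(3) and Serre's criterion.
\end{proof}

\section{$K$-classes and unions of components}

Write $K(N)$ for the $K$-polynomial of $N$, and $K_w=K(S/I_w)$.

\begin{proof}[Proof of theorem \ref{thm:K}]
The variety $E_{w_0}$ lies in the linear space where $X_{ij}=0$ for $i+j\le n$ and $Y_{ji}=0$ for $i+j\ge n+2$. The two have the same dimension, so $K_{w_0}=\Gamma_{w_0}$.

For a pair $u,v$, the elements $\alpha$ and $f$ have weights $q$ and $qx_a/x_{a+1}$. So \eqref{eq:ses1} and \eqref{eq:ses2} give
\[
K_u+qK_v=(1-qx_a/x_{a+1})\,K(S/J).
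\]
A one-dimensional $B_L$-module of weight $x_a^kx_{a+1}^l$ gives the line bundle $\OO(l-k)$ on $\PP^1$, whose equivariant Euler characteristic is $D_a(x_a^kx_{a+1}^l)$. Apply this to composition series of the bigraded pieces of $S/I_v$. We have $R\pi_*(\OO/\wti I_v)=S/J$, and the Hilbert series of $S$ is symmetric in $x$, so $K(S/J)=D_aK_v$. Thus the $K_w$ satisfy the recurrence of proposition \ref{prop:rec}.
\end{proof}

Knutson also conjectured in \cite[\S3]{Kn05} that, in our conventions, each union $\bigcup_{w'\ge w}E_{w'}$ is Cohen--Macaulay. We prove this for all upper and all lower sets in Bruhat order. Let $\mathfrak S_w(t;\tau)$ be the double Schubert polynomial, of degree $\ell(w)$. We use its standard vanishing property: the substitution $t_i=\tau_{w'(i)}$ gives zero unless $w'\ge w$, and gives a nonzero product of differences $\tau_i-\tau_j$ when $w'=w$.

\begin{Theorem}\label{thm:unions}
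Let $D\subseteq\Sn$ be a lower set in Bruhat order. Then $\bigcup_{w\in D}E_w$ and $\bigcup_{w\notin D}E_w$ are Cohen--Macaulay. The ideal of $\bigcup_{w\in D}E_w$ is generated by \emph{(E1)} and the $\mathfrak S_w(t;\tau)$ with $w\notin D$, and its $K$-polynomial is $\sum_{w\in D}q^{\ell(w)}\Gamma_w$.
\end{Theorem}

\begin{proof}
We first show that $\Sigma:=\sum_{w\in\Sn}q^{\ell(w)}K_w$ equals
\begin{equation}\label{eq:sum}
\prod_{i<j}(1-qx_i/x_j)(1-qy_j/y_i),
\end{equation}
which is the $K$-polynomial of the complete intersection $E$. Group the terms of $\Sigma$ into pairs $u,v$. The recurrence shows that $\Sigma/(1-qx_a/x_{a+1})$ is $s_a$-invariant. So $\Sigma/\prod_{i<j}(1-qx_i/x_j)$ is symmetric in $x$, and therefore has no pole along any of these factors. By transposition, $\Sigma$ is also divisible by the factors in $y$.

The recurrence bounds the total degree of $q^{\ell(w)}K_w$ in $A,B$ by $2(n^2-n)$, which is the degree of \eqref{eq:sum}. Both $\Sigma$ and \eqref{eq:sum} equal $1$ at $A=B=0$. So they agree.

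Now list the permutations as $w_1,w_2,\ldots$, compatibly with Bruhat order and with $D$ coming first. Let $J_k$ be generated by (E1) and the $\mathfrak S_{w_l}(t;\tau)$ with $l>k$. Then $J_0=S$, and $J_{n!}$ defines $E$. The module $J_{k-1}/J_k$ is generated by $\mathfrak S_{w_k}$. The prime $I_{w_k}$ contains $J_k$ but not $\mathfrak S_{w_k}$. So there is a surjection
\[
J_{k-1}/J_k\twoheadrightarrow S/I_{w_k},\qquad \mathfrak S_{w_k}\mapsto1,
\]
which shifts weights by $q^{\ell(w_k)}$. By \eqref{eq:sum}, the Hilbert series of the sources and of the shifted targets have the same sum. So each of these maps is an isomorphism.

Thus $S/J_k$ is filtered by the Cohen--Macaulay modules $S/I_{w_l}$, $l\le k$, all of the same dimension. So it is Cohen--Macaulay, with the stated $K$-polynomial. It is also reduced: an element of $J_{l-1}\setminus J_l$ does not vanish on $E_{w_l}$, so $J_k=\bigcap_{l\le k}I_{w_l}$.

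Finally, the two unions are linked in the reduced complete intersection $E$. So the second is Cohen--Macaulay because the first is \cite[theorem 21.23]{Ei}.
\end{proof}

One related statement in \cite[\S3]{Kn05} is not settled here: that (E1) and the rank conditions for $w$ generate the ideal of $\bigcup_{w'\ge w}E_{w'}$.

\section{Embedded components}

Over $\mathbb C$, \cite[theorem 6]{KZJ24} gives an equivariant degeneration of $E_w$ to a union of complete intersections $F_\delta$, one for each GPD $\delta$ for $w$, possibly with embedded components. The equations of $F_\delta$ are $X_{ij}=0$ at the straight tiles, $Y_{ji}=0$ at the blank tiles, and some equations bilinear in $X$ and $Y$. It is conjectured in \cite{KZJ25} that there are no embedded components, and in view of theorem \ref{thm:K} one might expect this. However, two bumpless pipe dreams can have the same blank tiles \cite{HPW,KW}, and this known fact is an obstruction.

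\begin{Theorem}
For $w=214365$, the reduced scheme $\bigcup_\delta F_\delta$ and the variety $E_w$ have different bigraded Hilbert series. Hence the degeneration has embedded components.
\end{Theorem}

\begin{proof}
We compare the parts of degree $0$ in $X$. These are the coordinate rings of the projections to $Y$.

The projection of $E_w$ is a matrix Schubert variety of codimension $\ell(w)=3$. By \cite[theorem 1(2) and \S2]{KZJ24}, every GPD for $w$ has at least three blank tiles, and the degree of this variety is the number of GPDs with exactly three.

The projection of $F_\delta$ is the coordinate subspace where $Y_{ji}=0$ at the blank tiles of $\delta$. So the degree of the projection of $\bigcup_\delta F_\delta$ is the number of \emph{distinct} sets of three blank tiles that occur. Here is a GPD for $w$, with $+$ for a crossing and $\cdot$ for a blank:
\[
\begin{matrix}
+&\lrcorner&|&|&|&|\\
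\lrcorner&\ulcorner&+&\lrcorner&|&|\\
-&\lrcorner&|&\ulcorner&\lrcorner&|\\
-&-&\lrcorner&|&\ulcorner&\lrcorner\\
-&-&-&+&\lrcorner&\cdot\\
-&-&-&\lrcorner&\cdot&\cdot
\end{matrix}
\]
Its reflection in the main diagonal is a GPD for $w^{-1}=w$ with the same three blanks. The two differ at the tile $(2,3)$. So the second degree is smaller than the first.
\end{proof}

\end{document}
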